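\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,cite}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\iy}{\infty}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ip}[thm]{Inverse Problem}

\begin{document}

\begin{center}
{\large\bf Krein's uniqueness theorem for strings with complex mass}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We extend the uniqueness theorem of Krein and de Branges to non-self-adjoint strings. There is an absolute constant $\theta_0>0$ such that the Weyl function determines a string among all strings whose mass is a complex measure with values in the sector $|\arg\zeta|\le\theta_0$. No regularity of the modulus or of the argument is required, and the length and the total mass may be infinite. We deduce uniqueness theorems for two spectra, for problems with entire functions in a boundary condition, and for the Hochstadt-Lieberman problem. The proof replaces the ordering theorem of de Branges with a growth theorem for subharmonic functions.

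\section{Introduction}

This paper is concerned with recovering the coefficient $\mu$ of the string equation
\begin{equation}\label{eq}
-y''=\la y\mu,\qquad x\in[0,L),\quad 0<L\le\iy .
\end{equation}
Here $\mu$ is a locally finite complex measure on $[0,L)$. For $d\mu=w\,dx$ this is the Sturm-Liouville equation $-y''=\la w(x)y$. Non-real weights $w$ describe, for example, layered media with absorption.

For $\mu\ge0$, the Weyl function determines $L$ and $\mu$. This is the uniqueness part of Krein's theorem \cite{KK,DM}, and its proof rests on de Branges' ordering theorem for Hilbert spaces of entire functions \cite{dB}. Eckhardt and Kostenko \cite{EK} extended it to real signed measures, where a self-adjoint realization is still available.

Much is also known when the leading coefficients are real and only the potential is complex (see \cite{FY,BPW,But,PS}). In that setting, Bondarenko \cite{Bond} gave a unified treatment of partial inverse problems, such as the Hochstadt-Lieberman problem \cite{HL}. She encoded the known part of the operator by entire functions in a boundary condition and reduced the problem to recovery from the Weyl function. For a complex \emph{weight}, this last step is the main difficulty. Uniqueness theorems were obtained by Yurko \cite{Y1,Y2} and Golubkov \cite{G1,G2} for equations with piecewise constant complex weights and for certain equations reducible to these on curves. We know of no earlier theorem for general measurable complex weights, even with arbitrarily small argument.

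We study the following problem, whose data are defined in Section~2.

\begin{ip}\label{ip}
Suppose that the values of $\mu$ lie in a known sector. Given the Weyl function $W$, find $L$ and $\mu$.
\end{ip}

We prove that the solution is unique if the opening of the sector does not exceed an absolute constant. The constant is independent of all norms and moduli of continuity, so the theorem contains Krein's uniqueness theorem in full. It is obtained by compactness, and we give no numerical value. Some restriction on the opening is necessary, since uniqueness fails in every sector wider than a half-plane. The optimal opening is not determined here.

The usual methods do not apply to Inverse Problem~\ref{ip}. There is no positive spectral measure and hence no chain of de Branges spaces. Even for smooth $w$, the Liouville transformation maps the interval onto a complex curve that depends on the unknown coefficient. We retain the comparison matrix of the method of spectral mappings \cite{FY}, but match points of the two strings separately at each scale of the spectral parameter. A theorem on subharmonic functions shows that one number, the \emph{asymmetry}, controls the size of this matrix. A selection argument then shows that the asymmetry stays bounded. The count of nodal domains in that theorem uses Carleman's method, which also underlies de Branges' proof and the monotonicity formula of \cite{ACF}.

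Section~2 contains the definitions and the main results, which are proved in Section~3. Section~4 treats the Hochstadt-Lieberman problem. The theorem on subharmonic functions is proved in the Appendix, which is independent of the other proofs.

\section{Main results}

Let $0\le\theta\le\pi/3$. A pair $(L,\mu)\ne(\iy,0)$ is called a \emph{$\theta$-string} if
$$
d\mu=e^{i\alpha(x)}\,d|\mu|,\qquad |\alpha(x)|\le\theta .
$$
It is \emph{regular} if $L$ and $|\mu|([0,L))$ are finite. We extend $\mu$ by zero to $x<0$, put $z=-\la$, and consider continuous distributional solutions of $y''=zy\mu$ on $(-\iy,L)$. The symbol $y'$ denotes the left derivative.

Let $\vp(x,z)$ and $S(x,z)$ be the solutions equal to $1$ and to $x$, respectively, for $x\le0$. By successive approximations, they and their derivatives are entire in $z$ and bounded by $C\exp(C|z|^{1/2})$, locally uniformly in $x$. The \emph{Weyl function} is
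\begin{equation}\label{W}
W(z):=\lim_{x\to L}\frac{S(x,z)}{\vp(x,z)}=\int_0^L\frac{dx}{\vp(x,z)^2},\qquad z>0 .
\end{equation}
Its existence is shown in Lemma~\ref{lem:dir}. Objects belonging to a second string carry a tilde.

\begin{thm}\label{thm:main}
There is an absolute constant $\theta_0>0$ with the following property. If two $\theta_0$-strings satisfy $W=\tilde W$, then $L=\tilde L$ and $\mu=\tilde\mu$.
\end{thm}

By rotating $\la$, one obtains the same result for any sector of opening $2\theta_0$. For a regular string, $W=S(L,\cdot)/\vp(L,\cdot)$, with $S(L,0)=L$ and $\vp(L,0)=1$. Hadamard's factorization theorem therefore gives a two-spectra theorem.

\begin{cor}\label{cor:two}
A regular $\theta_0$-string of given length is determined, among such strings, by the spectra of \eqref{eq} under the conditions $y(0)=y(L)=0$ and $y'(0)=y(L)=0$, counted with algebraic multiplicities.
\end{cor}

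Next, following \cite{Bond}, consider a regular string with the boundary conditions
\begin{equation}\label{bc}
f_1(\la)y'(0)+f_2(\la)y(0)=0,\qquad y(L)=0,
\end{equation}
where $f_1,f_2$ are arbitrary entire functions. A \emph{subspectrum} is a sequence of zeros of
$$
\Delta(\la):=f_2(\la)S(L,-\la)-f_1(\la)\vp(L,-\la)
$$
in which no zero is repeated more often than its multiplicity. Let $w$ be the density of the absolutely continuous part of $\mu$, and put $T:=\Re\int_0^L\sqrt{w}\,dx$, with the principal branch of the root.

\begin{thm}\label{thm:ent}
Let two regular $\theta_0$-strings have a common subspectrum $\{\la_n\}$ under the same conditions \eqref{bc}. Suppose that $\la_n\ne0$, $\sum|\la_n|^{-1}<\iy$, $|f_1(\la_n)|+|f_2(\la_n)|>0$, and
\begin{equation}\label{dens}
\liminf_{r\to+\iy}r^{-1/2}\sum_n\log|1+r/\la_n|>T+\tilde T .
\end{equation}
Then the strings coincide.
\end{thm}

For example, \eqref{dens} holds if $\la_n\sim(\pi n/T_0)^2$ with $T_0>T+\tilde T$. The last statement of this section shows that the sector cannot be arbitrary.

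\begin{prop}\label{prop:ex}
For every $\theta>\pi/2$ there are two different integrable weights on a finite interval, both with $|\arg w|<\theta$, that have the same transfer matrix for all $\la$.
\end{prop}

\section{Proofs}

Put $\Sigma_\beta:=\{z\ne0:|\arg z|<\pi-\beta\}$ and $\CC_+:=\{\Im z>0\}$. For a real function $u$ on $\Sigma_\beta$, write
$$
u^e(z):=\tfrac12(u(z)+u(\bar z)),\qquad u^o(z):=\tfrac12(u(z)-u(\bar z)).
$$
The notation $X\asymp Y$ means that $X/Y$ lies between two positive constants. When sequences are involved, these constants do not depend on the index.

We begin with one $\theta$-string. For $z\in\Sigma_\theta$, let $\Gamma(z)$ be the closed convex cone generated by $1$ and $ze^{\pm i\theta}$. Its opening is less than $\pi$. For $x<L$ and $r>0$ define the \emph{local length} $d$ and the \emph{local mass} $m$ by
\begin{equation}\label{d}
\frac1{d(x,r)}:=\inf_y\Big(\int|y'|^2\,dt+r\int|y|^2\,d|\mu|\Big),\qquad m(x,r):=\frac1{r\,d(x,r)} .
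\end{equation}
The infimum is over locally absolutely continuous $y$ on $(-\iy,L)$ that vanish near $L$ and satisfy $y(x)=1$. Both $d$ and $m$ are nonincreasing in $r$. Consequently, multiplying $r$ by $K\ge1$ changes each of them by a factor of at most $K$.

\begin{lem}\label{lem:dir}
The function \eqref{W} exists and extends analytically to $\Sigma_\theta$. Put $\psi:=W\vp-S$ and $G:=\vp\psi$.

(i) For $z\in\Sigma_\theta$ we have $G\ne0$. The functions $a:=\vp'/\vp$ and $b:=-\psi'/\psi$ take values in $\Gamma(z)$, and $1/G=a+b$.

(ii) $d(x,r)/2\le|G(x,r)|\le2d(x,r)$ for $r>0$.

(iii) If $\beta>0$, $\theta\le\beta/2$ and $z\in\Sigma_\beta$, then $\big|\log|G(x,rz)/G(x,r)|\big|\le C_\beta(1+|\log|z||)$, where $C_\beta$ depends only on $\beta$.

(iv) $W(z)\to L$ as $z\to0$ with $\Re z\ge0$.
\end{lem}

\begin{proof}
First let the string be regular. Integration by parts shows that $\bar\vp\vp'(x)$ and $-\bar\psi\psi'(x)$ are equal to $\int|y'|^2dt+z\int|y|^2d\mu$, with $y=\vp$ on $(-\iy,x)$ and $y=\psi$ on $[x,L)$, respectively. This expression lies in $\Gamma(z)$ and can vanish only for constant $y$. Together with $\vp'\psi-\vp\psi'=1$, this proves (i).

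Let $z=r$, and let $y_0$ equal $\vp/\vp(x)$ to the left of $x$ and $\psi/\psi(x)$ to the right. Denote the form in \eqref{d} by $\|y\|^2$. For $y=y_0$, and for every competitor $y$ in \eqref{d},
$$
1/G(x,r)=\int y_0'\bar y'\,dt+r\int y_0\bar y\,d\mu .
$$
Hence $\frac12\|y_0\|^2\le|1/G|\le\|y_0\|\|y\|$, which gives (ii).

For a general string, cut it at $L'<L$ and let $L'\to L$. The Riccati equation
\begin{equation}\label{ric}
a'=z\mu-a^2
\end{equation}
gives $|\vp|''=|\vp|(r\Re\mu+(\Im a)^2)$ for $z=r$. Thus $|\vp|\ge1$ is convex, and it is nonconstant if $\mu\ne0$. So the integral \eqref{W} converges. The functions $G(x,\cdot)$ of the cut strings therefore converge on $(0,\iy)$, and the limit satisfies (ii). They omit $(-\iy,0]$, so the theorems of Vitali and Hurwitz give a zero-free limit in $\Sigma_\theta$. Since $W=G(0,\cdot)$, this proves the extension of $W$ and (i).

Statement (iii) follows from the gradient estimate for the harmonic function $\arg G$, which is bounded by $\pi$ in $\Sigma_{\beta/2}$. If $L=\iy$, then $d(0,r)\to\iy$ as $r\to0$, and (iv) follows. If $L<\iy$, use $W=S/\vp+G/\vp^2$ and $d(x,r)\le L-x$, and let first $z\to0$ and then $x\to L$.
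\end{proof}

We can now write $\vp=\sqrt G\,e^{\ell}$ and $\psi=\sqrt G\,e^{-\ell}$, where
$$
\ell(x,z):=-\frac12\log W(z)+\frac12\int_0^x\frac{dt}{G(t,z)} .
$$
For $z=r$, the ratio $\psi/\vp$ equals $W-x$ when $x<0$ and tends to zero as $x\to L$. Also $|\arg G|\le\theta$. Hence $\Re\ell(\cdot,r)$ is an increasing bijection of $(-\iy,L)$ onto $\RR$. Put
$$
\dist_r(x,x'):=\Big|\int_x^{x'}\frac{dt}{d(t,r)}\Big| .
$$
Lemma~\ref{lem:dir} gives $|a|+|b|\le4/d$ for $z=r$. Since $G'/G=a-b$, we obtain
\begin{equation}\label{har}
|\Re(\ell(x,r)-\ell(x',r))|\asymp\dist_r(x,x'),\qquad d(x',r)\le4e^{4\dist_r(x,x')}d(x,r).
\end{equation}

Now consider two $\theta$-strings with $W=\tilde W$. By Lemma~\ref{lem:dir}(iv), $L=\tilde L$. The matrix
\begin{equation}\label{Pi}
\Pi(x,s,z):=\begin{pmatrix}\vp&\psi\\ \vp'&\psi'\end{pmatrix}(x,z)\,
\begin{pmatrix}\tilde\vp&\tilde\psi\\ \tilde\vp'&\tilde\psi'\end{pmatrix}^{-1}(s,z)
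\end{equation}
does not change when $\psi,\tilde\psi$ are replaced by $S,\tilde S$. So it is entire in $z$, and
$$
\det\Pi=1,\qquad \log\|\Pi\|=O(|z|^{1/2}),\qquad \Pi(x,s,0)=\begin{pmatrix}1&x-s\\0&1\end{pmatrix}.
$$

Given $(x,r)$, choose $s=s(x,r)$ by the condition $\Re\tilde\ell(s,r)=\Re\ell(x,r)$. Put
$$
D:=\diag(|G(x,r)|^{-1/2},|G(x,r)|^{1/2}),\qquad
B(z):=D\sqrt{G}\begin{pmatrix}1&1\\a&-b\end{pmatrix}(x,rz),
$$
and define $\tilde D,\tilde B$ in the same way at the point $s$. With $E(z):=\ell(x,rz)-\tilde\ell(s,rz)$ we get
\begin{equation}\label{P}
P(z):=D\,\Pi(x,s,rz)\tilde D^{-1}=B(z)\diag(e^{E(z)},e^{-E(z)})\tilde B(z)^{-1}.
\end{equation}
Let $u:=\Re E$, so that $u(1)=0$. We call
$$
h(x,r):=|u^o(i)|
$$
the \emph{asymmetry}. It is continuous in $(x,r)$ and vanishes for $x\le0$. For real strings it vanishes identically.

\begin{lem}\label{lem:P}
There are absolute constants $\theta_1>0$ and $C$ such that, for $\theta\le\theta_1$ and all $(x,r)$,
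$$
\log\|P(z)\|\le C(1+h(x,r))(1+|z|)^{5/4},\qquad z\in\CC .
$$
\end{lem}

\begin{proof}
Take $\beta$ from Theorem~\ref{thm:sub} and $\theta_1:=\beta/2$. In $\Sigma_\beta$ we have $|a|+|b|\le C_\beta|a+b|$. Since $\det B=-1$, Lemma~\ref{lem:dir}(iii) gives
\begin{equation}\label{B}
\log\|B^{\pm1}(z)\|\le C_\beta(1+|\log|z||),\qquad z\in\Sigma_\beta,
\end{equation}
and likewise for $\tilde B$. The function $U:=\log\|P\|$ is nonnegative and subharmonic. By \eqref{P}, it satisfies $|U-|u||\le A\beta(1+|\log|z||)$ in $\Sigma_\beta$, with an absolute constant $A$. Apply Theorem~\ref{thm:sub} to $(U/N,u/N)$, where $N:=\max\{A,\max_{|z|\le1}U\}$. Its part (ii) gives $N\le A+h/\beta$, and its part (i) then gives the estimate.
\end{proof}

Our aim is to prove that $h<1$ when $\theta$ is small. The next lemma describes the strings near a point of the level set $\mathcal T:=\{(x,r):h(x,r)=1\}$.

\begin{lem}\label{lem:T}
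Consider pairs of $\theta_n$-strings with $W_n=\tilde W_n$ and $\theta_n\to0$, and let $(x_n,r_n)\in\mathcal T_n$.

(i) Along a subsequence, there are $K>1$ and $R_n\to\iy$ such that, whenever $\dist_{r_n}(x',x_n)\le R_n$, one has $(x',r')\in\mathcal T_n$ for some $r'\in[r_n/K,Kr_n]$.

(ii) There do not exist $\delta>0$ and $R_n\to\iy$ such that $d_n(x',r_n)\ge\delta\,d_n(x_n,r_n)$ whenever $\dist_{r_n}(x',x_n)\le R_n$.
\end{lem}

\begin{proof}
\textsf{Step 1. The limit.} Form the objects \eqref{P} at $(x_n,r_n)$. For every $\beta>0$, the estimate \eqref{B} holds for large $n$. Together with Lemma~\ref{lem:P}, this gives a subsequence along which $P_n\to P$ locally uniformly in $\CC$, while
$$
B_n\to B,\quad\tilde B_n\to\tilde B,\quad E_n-2\pi ik_n\to E,\quad
\frac{G_n(x_n,r_nz)}{|G_n(x_n,r_n)|}\to g(z)
$$
locally uniformly in $\Sigma_0$, for suitable integers $k_n$. Put $u=\Re E$, so that $|u^o(i)|=1$.

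Write $F^\#(z):=\overline{F(\bar z)}$, entrywise for matrices. Since $\theta_n\to0$, we have $B^\#=B$ and $\tilde B^\#=\tilde B$. The matrix $P(0)$ is real. Hence the entire matrix $Q:=P(P^\#)^{-1}$ satisfies $Q(0)=I$. With $i\omega:=E-E^\#$, we have $Q=B\diag(e^{i\omega},e^{-i\omega})B^{-1}$, so
\begin{equation}\label{Q}
\operatorname{tr}Q=2\cos\omega,\qquad Q_{12}=2ig\sin\omega,\qquad \Im\omega=-2u^o .
\end{equation}
Thus $2|u^o|$ is the logarithm of the spectral radius of $Q$. This function is continuous and subharmonic in $\CC$, vanishes at $0$, and is $O(|z|^{5/4})$ at infinity. Being nonconstant, it is unbounded. By Lemma~\ref{lem:adm}(i), applied to $u^o$, the function $u^o$ has one sign in $\CC_+$, and
\begin{equation}\label{uo}
|u^o(i\rho)|\to0\quad(\rho\to0),\qquad |u^o(i\rho)|\to\iy\quad(\rho\to\iy).
\end{equation}

It follows that one of $\pm\omega$ is a nonconstant Herglotz function, analytic and real on $(0,\iy)$. By its integral representation, $|\omega'|$ is positive and nonincreasing there. Since $\cos\omega(\rho)\to1$ as $\rho\to0$, we have $\omega(0+)\in2\pi\mathbb Z$, and hence $|\sin\omega(\rho)|\ge c\rho$ for small $\rho$, with $c>0$. But $Q_{12}(\rho)=O(\rho)$. So \eqref{Q} yields
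\begin{equation}\label{g}
g(\rho)=O(1),\qquad\rho\to0+ .
\end{equation}

\textsf{Step 2. Proof of (i).} Fix $\rho>0$, and let $\dist_{r_n}(x_n',x_n)$ be bounded. By Lemma~\ref{lem:dir}, the functions $\ell_n(x_n',r_nz)-\ell_n(x_n,r_nz)$ are locally bounded in $\Sigma_0$. Their limits are real on $(0,\iy)$, so the odd parts of their real parts tend to zero.

Put $s_n=s(x_n,r_n)$ and $s_n'=s(x_n',\rho r_n)$. The quantity
$$
\Re\big(\tilde\ell_n(s_n',\rho r_n)-\tilde\ell_n(s_n,\rho r_n)\big)
=\Re\big(\ell_n(x_n',\rho r_n)-\ell_n(x_n,\rho r_n)\big)+u_n(\rho)
$$
is bounded. By \eqref{har}, the same reasoning therefore applies to $\tilde\ell_n(s_n',r_nz)-\tilde\ell_n(s_n,r_nz)$. Consequently $h_n(x_n',\rho r_n)\to|u^o(i\rho)|$. By \eqref{uo}, we can choose $K$ with $|u^o(i/K)|<1<|u^o(iK)|$. The intermediate value theorem now gives (i) for each fixed radius and large $n$, and hence for some $R_n\to\iy$.

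\textsf{Step 3. Proof of (ii).} Suppose that $\delta$ and $R_n$ exist, and put $l_n=d_n(x_n,r_n)$. Fix $R\ge1$ and let $J=\{x':\dist_{r_n}(x',x_n)\le R\}$. For large $n$, the interval $J$ contains $[x_n-\delta Rl_n,x_n+\delta Rl_n]$. Integrating \eqref{ric} over $J$ and using $|a|\le4/d$, we get $r_n|\mu_n|(\operatorname{int}J)\le CR/l_n$, where $C$ depends only on $\delta$. The tent function of half-width $\delta Rl_n$ in \eqref{d} then gives
$$
l_n/d_n(x_n,\rho r_n)\le C(R^{-1}+\rho R).
$$
Taking $R=\rho^{-1/2}$ and $n\to\iy$, we find $g(\rho)\ge c\rho^{-1/2}$ for $\rho\le1$. This contradicts \eqref{g}.
\end{proof}

\begin{lem}\label{lem:h}
There is an absolute constant $\theta_0\in(0,\theta_1]$ such that $h<1$ for every pair of $\theta_0$-strings with $W=\tilde W$.
\end{lem}

\begin{proof}
\textsf{Step 1.} Fix one pair of strings and $0<x_*<s_*<L$. We claim that $r$ is bounded away from zero on $\mathcal T\cap\{x\le x_*\}$. As $z\to0$,
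$$
\exp\big(-2(\ell(x,z)-\ell(0,z))\big)=1-\frac{x+o(1)}{W(z)}
$$
uniformly for $0\le x\le s_*$, and the same holds for $\tilde\ell$. Since $W(r)\to L$ and $|\arg W(r)|\le\pi/3$, we have $|W(r)-s_*+o(1)|<|W(r)-x_*+o(1)|$ for small $r$. Thus $0\le s(x,r)\le s_*$ for $0\le x\le x_*$. At both points $z=\pm ir$, the displayed expression tends to $1-x/L$. Therefore $h(x,r)\to0$ as $r\to0$, uniformly for $x\le x_*$, and the claim follows. By monotonicity in $r$, both $d$ and $m$ are bounded on $\mathcal T\cap\{x\le x_*\}$.

\textsf{Step 2.} Suppose that the lemma is false. Since $h(0,r)=0$, there are pairs with $\theta_n\to0$ and $\mathcal T_n\ne\emptyset$. We suppress the index $n$ and pass to subsequences when needed.

For each pair choose $x_*$ such that $\mathcal T\cap\{x\le x_*\}$ is nonempty. Choose a point $(x,r)$ of this set at which $d$ is at least half of its supremum over the set. Decreasing $r$ only increases $d$, so we may assume that $r$ is the least number with $(x,r)\in\mathcal T$. Then choose a point $(y,\rho)$ of
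$$
\mathcal T':=\{(x',r')\in\mathcal T:x'\le x\}
$$
at which $m$ is at least half of its supremum over $\mathcal T'$.

Apply Lemma~\ref{lem:T}(i) at $(y,\rho)$. If $x'\le x$ and $\dist_\rho(x',y)\le R_n$, then $(x',r')\in\mathcal T'$ for some $r'\in[\rho/K,K\rho]$. Hence $m(x',\rho)\le2Km(y,\rho)$, that is,
$$
d(x',\rho)\ge d(y,\rho)/(2K).
$$
By Lemma~\ref{lem:T}(ii), $\dist_\rho(x,y)$ must stay bounded. In particular, $(x,r')\in\mathcal T$ for some $r'\asymp\rho$. Since $r\le r'$, \eqref{har} gives
$$
m(x,r)\ge m(x,r')\asymp m(x,\rho)\asymp m(y,\rho).
$$
Thus $(x,r)$ maximizes both $d$ and $m$ on $\mathcal T'$, up to factors independent of $n$.

Now apply Lemma~\ref{lem:T}(i) at $(x,r)$, with new $K$ and $R_n$. The two maximality properties give
$$
d(x',r)\asymp d(x,r)\qquad\text{for }x'\le x,\ \dist_r(x',x)\le R_n .
$$
Take $x''<x$ with $\dist_r(x'',x)=R_n/2$, and $r''\asymp r$ with $(x'',r'')\in\mathcal T$. These points contradict Lemma~\ref{lem:T}(ii).
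\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We already know that $L=\tilde L$. By Lemmas~\ref{lem:P} and~\ref{lem:h}, $\|P(z)\|\le C$ for $|z|\le1$ and all $(x,r)$. The entry $P_{11}(0)$ shows that $|\tilde G(s,r)|\le C|G(x,r)|$. The entry $P_{12}$ then gives
\begin{equation}\label{fin}
|\Pi_{12}(x,s(x,r),z)|\le Cd(x,r),\qquad|z|\le r .
\end{equation}

Let $x\in\supp\mu$ and let $\varepsilon>0$ be small. A competitor in \eqref{d} either has modulus at least $1/2$ on $(x-\varepsilon,x+\varepsilon)$ or satisfies $\int|y'|^2\ge1/(4\varepsilon)$. So $d(x,r)\to0$ as $r\to\iy$. Taking $z=0$ in \eqref{fin}, we get $s(x,r)\to x$, and then $\Pi_{12}(x,x,\cdot)\equiv0$. Since $\det\Pi=1$, the function $\Pi_{11}(x,x,\cdot)$ has no zeros. Its order is at most $1/2$, so it is identically $1$. Now \eqref{Pi} gives $\vp(x,\cdot)=\tilde\vp(x,\cdot)$.

By symmetry, $\vp=\tilde\vp$ on $X:=(-\iy,0]\cup\supp\mu\cup\supp\tilde\mu$. Both functions are affine on the complementary intervals, so they agree on $(-\iy,x^*)$, where $x^*=\sup X$. Hence $\mu=\tilde\mu$ there. If $x^*<L$, then $W=\tilde W$ also gives $b(x^*,z)=\tilde b(x^*,z)$. Since $b(x^*,z)=z\mu(\{x^*\})+1/(L-x^*)$, the atoms at $x^*$ agree as well.
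\end{proof}

For Theorem~\ref{thm:ent} we need the following asymptotics, which is classical for positive measures.

\begin{lem}\label{lem:as}
For a regular $\theta$-string, $r^{-1/2}\log|\vp(L,r)|\to T$ as $r\to+\iy$.
\end{lem}

\begin{proof}
We have $\log|\vp(L,r)|=\int_0^L\Re a(x,r)\,dx$. We may assume that $\mu\ne0$ and continue the string to infinity with zero mass. Tent functions in \eqref{d} give
$$
|a(x,r)|\le8/t+4r|\mu|((x-t,x+t)),\qquad t>0 .
$$
Hence $|a|\le16\sqrt{r\mu^*(x)}$, where $\mu^*$ is the maximal function of $|\mu|$. By the weak type inequality, $\sqrt{\mu^*}\in L_1(0,L)$.

Let $x$ be a Lebesgue point of $\mu$. The functions $t\mapsto r^{-1/2}a(x+tr^{-1/2},r)$ are locally bounded as $r\to\iy$. By \eqref{ric} and Helly's theorem, they have subsequential limits, and each limit solves $\alpha'=w(x)-\alpha^2$ on $\RR$ with $\Re\alpha\ge0$. Explicit integration shows that every solution other than the constant $\sqrt{w(x)}$ has negative real part near $-\iy$. So $r^{-1/2}a(x,r)\to\sqrt{w(x)}$, and dominated convergence applies.
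\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Evaluate each solution at the right end of its string, and put $F:=S\tilde\vp-\vp\tilde S$. For $z=-\la$,
$$
f_2F=\Delta\tilde\vp-\vp\tilde\Delta,\qquad f_1F=\Delta\tilde S-S\tilde\Delta .
$$
So $F$ vanishes at the points $-\la_n$ with the required multiplicities. By Hadamard's theorem, $F_0(z):=F(z)/\prod(1+z/\la_n)$ is entire and bounded by $C\exp(C|z|^{1/2})$. Lemma~\ref{lem:as}, the bound $|W(r)|\le2L$, and \eqref{dens} give $F_0(r)=O(e^{-\varepsilon\sqrt r})$ for some $\varepsilon>0$. Thus $F_0(k^2)$ has exponential type and decays exponentially on $\RR$, so it vanishes identically. Hence $W=\tilde W$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
We use the familiar device of trivial monodromy (cf. \cite{Ish}). For $x=(\zeta+\zeta^{-1})/2$, $|\zeta|<1$, and $0<\kappa<1$, put
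$$
w(x):=1-\Big(\frac{1+\zeta^4}{1-\zeta^4}\Big)^\kappa .
$$
This function is analytic in $\CC\setminus[-1,1]$ and is $O(x^{-4})$ at infinity. The substitution $y(x)=xv(1/x)$ turns $-y''=\la wy$ into an equation with analytic coefficients at $0$. So all solutions are single-valued outside $[-1,1]$, and the transfer matrices along the upper and lower halves of each ellipse $|\zeta|=\rho$ coincide.

As a function of $\zeta$, $w$ lies in the Hardy class $H^1$. Letting $\rho\to1$, we see that its boundary values $w_\pm\in L_1(-1,1)$ have the same transfer matrix. They are complex conjugate and non-real almost everywhere, and $|\arg w_\pm|<\pi-\pi\kappa/2$. It remains to take $\kappa$ close to $1$.
\end{proof}

\section{Hochstadt-Lieberman problem}

Consider a regular string with the boundary conditions $y'(0)=y(L)=0$, and let $0<c<L$.

\begin{ip}
Given $L$, the restriction of $\mu$ to $[0,c)$, and the spectrum with algebraic multiplicities, find $\mu$ on $[c,L)$.
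\end{ip}

For strings, the role of half of the interval is played by half of the travel time $T$.

\begin{thm}
Let two regular $\theta_0$-strings of length $L$ have the same spectrum and agree on $[0,c)$. If
$$
\Re\int_c^L\sqrt w\,dx<\Re\int_0^c\sqrt w\,dx,
$$
then $\mu=\tilde\mu$.
\end{thm}

\begin{proof}
Denote the left and right sides of the inequality by $T_1$ and $T_2$. We have $\vp(L,z)=\prod(1+z/\la_n)=\tilde\vp(L,z)$, so Lemma~\ref{lem:as} gives $\tilde T_1=T_1$. As in \cite{Bond}, regard $\{\la_n\}$ as the spectrum of the string on $[c,L)$ under the conditions \eqref{bc}, with left end $c$ and
$$
f_1(\la)=\vp(c,-\la),\qquad f_2(\la)=-\vp'(c,-\la).
$$
These functions have no common zeros. By Lemma~\ref{lem:as}, the left side of \eqref{dens} equals $T_1+T_2$, which exceeds $T_1+\tilde T_1$. Theorem~\ref{thm:ent} completes the proof.
\end{proof}

\section*{Appendix. A growth theorem for subharmonic functions}
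\setcounter{section}{5}\setcounter{equation}{0}\setcounter{thm}{0}

Let $0<\beta<1$. We call $(U,u)$ a \emph{$\beta$-pair} if $U\ge0$ is subharmonic in $\CC$, $M(r):=\max_{|z|\le r}U=O(\sqrt r)$ as $r\to\iy$, $u$ is harmonic in $\Sigma_\beta$, and
\begin{equation}\label{pair}
\big|U(z)-|u(z)|\big|\le\beta(1+|\log|z||),\qquad z\in\Sigma_\beta .
\end{equation}
No bound is imposed on the constant in $O(\sqrt r)$.

\begin{thm}\label{thm:sub}
There are absolute constants $\beta\in(0,1)$ and $C$ such that every $\beta$-pair has the following properties.

(i) If $M(1)\le1$, then $M(r)\le Cr^{5/4}$ for $r\ge1$.

(ii) If $M(1)=1$ and $u(1)=0$, then $|u^o(i)|\ge\beta$.
\end{thm}

We first study the limiting case $\beta=0$. A harmonic function $u$ in $\Sigma_0$ is called \emph{admissible} if $|u|$ extends to a subharmonic function $U$ in $\CC$ with $M(r)=O(r^{5/4})$ at infinity. It is called \emph{expanding} if, in addition, $u^e\not\equiv0$ and $u^e(r)=O(r^{3/4})$ as $r\to0+$. Put
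$$
\Lambda(r):=u^o(ir)/u^e(r).
$$

\begin{lem}\label{lem:adm}
Let $u$ be admissible.

(i) The functions $|u^e|$ and $|u^o|$ extend subharmonically to $\CC$. The function $u^o$ does not change sign in $\CC_+$, the ratio $|u^o(ir)|/r$ is nonincreasing, and $\sup_{|z|\le r}|u^o|\le C|u^o(ir)|$.

(ii) If $u^e$ does not change sign, then $M(r)\le C_0rM(1)$ for $r\ge1$, with an absolute constant $C_0\ge1$. If it changes sign, then $\sup_{|z|\le r}|u^e|\ge cM(r)\ge c'r$ for large $r$, with some $c,c'>0$.

(iii) If $u$ is expanding, then $|u^e(r)|/r$ is positive and nondecreasing on $(0,\iy)$, and $|\Lambda|$ is nonincreasing. If, moreover, $\Lambda$ equals a constant $c\ne0$ on an interval, then $u$ is a multiple of $\Re z+c\Im z$.
\end{lem}

\begin{proof}
\textsf{Step 1. Subharmonicity.} Let $f$ be $u^e$ or $u^o$, and let $\Omega$ be a nodal domain of $f$, that is, a component of $\{f\ne0\}\cap\CC_+$. We claim that the even extension of $v:=|f|1_\Omega$ is subharmonic in $\CC$, after a correction on $\RR$.

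Put $p(z)=\pm u(z)$ and $q(z)=\pm u(\bar z)$ in $\CC_+$, with the signs chosen so that $g:=(p+q)/2$ equals $|f|$ on $\Omega$. The nonnegative subharmonic function $U$ belongs to the Sobolev space $H^1_{\rm loc}$. So $p,q,v$ belong to $H^1$ on half-discs, and their traces satisfy $|p|=|q|$. It follows that $0\le v\le g^+=\min(p^+,q^+)$ on $\RR$. Thus $N:=\min(p^+,q^+,v)$ has the same trace as $v$.

Let $0\le\chi\in C_0^\iy(\CC)$ be even in $\Im z$, and let $F(t)=\min(t/\delta,1)$. Test the inequality $\Delta U\ge0$ with the even extension of $\chi F(N)$. Since $p,q>0$ where $N>0$, we get
$$
\int_{\CC_+}\nabla g\cdot\nabla(\chi F(N))\le0 .
$$
The function $g$ is harmonic and $\chi(F(N)-F(v))$ has zero trace, so $N$ can be replaced by $v$. Dropping the nonnegative term $\chi F'(v)|\nabla v|^2$ and letting $\delta\to0$, we obtain $\int\nabla v\cdot\nabla\chi\le0$. This proves the claim. We also note that the traces satisfy
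\begin{equation}\label{tr}
u^eu^o=0\quad\text{a.e. on }\RR .
\end{equation}

\textsf{Step 2. Counting nodal domains.} Let $v_1,\dots,v_k$, $k\ge2$, be the even extensions corresponding to different nodal domains of $f$. Put $D_j(r)=\int_{|z|<r}|\nabla v_j|^2$. For almost every large $r$, the restrictions of the $v_j$ to $|z|=r$ are nonzero $H^1$ functions with disjoint positivity sets. Let $\omega_j$ be the largest angular length of an arc on which $v_j>0$. Subharmonicity and Wirtinger's inequality give
$$
D_j(r)\le\int_{|z|=r}v_j\,\partial_rv_j\,|dz|\le\frac{r\omega_j}{2\pi}D_j'(r).
$$
If $\sum2\pi/\omega_j\ge\kappa$ for these $r$, then $\prod D_j(r)\ge cr^\kappa$. By Caccioppoli's inequality,
\begin{equation}\label{carl}
\sup_{|z|\le r}|f|\ge cr^{\kappa/(2k)}\quad\text{for large }r .
\end{equation}
Since $\sum\omega_j\le2\pi$, we can take $\kappa=k^2$. As $3/2>5/4$, there are at most two nodal domains.

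Suppose that $f=u^o$ has two. Both $v_j$ vanish at $z=r$, and one of them, say $v_2$, vanishes at $z=-r$. Its arcs then come in conjugate pairs, so $\omega_1+2\omega_2\le2\pi$. This allows $\kappa=(1+\sqrt2)^2>5$, which contradicts the growth bound. Hence $u^o$ does not change sign in $\CC_+$.

If $f$ does not change sign in $\CC_+$, its Poisson representation shows that $|f(ir)|/r$ is nonincreasing and that the mean of $|f|$ over $|z|<2r$ is at most $C|f(ir)|$. Since $|f|$ is subharmonic, $\sup_{|z|\le r}|f|\le C|f(ir)|$. This proves (i) and the first part of (ii). The second part follows from \eqref{carl} with $k=2$, $\kappa=4$, because $u^o=O(|z|)$ at infinity.

\textsf{Step 3. Expanding functions.} A positive harmonic function in a disc slit along the negative axis is at least $c\sqrt r$ at small $r>0$, by Hopf's lemma in the variable $\sqrt z$. So $u^e$ changes sign in every neighborhood of $0$. It has exactly two nodal domains, and by Step~1 both are unbounded.

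The zero set of $u^e$ in $\CC_+$ contains no closed curve. A branch point or a second component would produce a third nodal domain. So the zero set is a single arc. Each of its ends converges to a point of $\RR\cup\{\iy\}$. Indeed, otherwise the arc would pass over some real interval at arbitrarily small heights. Then $u^e$ would have zero boundary values there and, after reflection, zero normal derivative, which is impossible. The ends must therefore be $0$ and $\iy$.

Changing the sign of $u$ if necessary, we have $u^e\ge0$ on $(0,\iy)$ and $u^e<0$ near $(-\iy,0)$. Thus $v:=-u^e$ extends subharmonically to $\CC\setminus\{0\}$ and, being locally bounded, to $\CC$. Its Riesz measure lies on the negative axis, and $v(0)\ge0$ by upper semicontinuity. Hadamard's representation for subharmonic functions of order less than two \cite[Ch.~4]{HK} gives
$$
v(z)=v(0)-t\Re z+\int_0^\iy\Big(\log\Big|1+\frac z\tau\Big|-1_{\{\tau>1\}}\frac{\Re z}\tau\Big)d\nu(\tau),\qquad t\in\RR,\quad\nu\ge0 .
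$$
Let $r\to0+$ in the inequality $v(r)\le0$. We get $v(0)=0$ and $t_0:=t-\int_{(0,1]}\tau^{-1}d\nu\ge0$. Therefore
$$
\frac{u^e(r)}r=t_0+\int_0^\iy\Big(\frac1\tau-\frac1r\log\Big(1+\frac r\tau\Big)\Big)d\nu(\tau).
$$
This function is positive, and it is strictly increasing unless $\nu=0$. Together with (i), this gives the monotonicity of $|\Lambda|$. If $\Lambda=c\ne0$ on an interval, then $\nu=0$ and $u^e=t_0\Re z$. By \eqref{tr}, the locally bounded function $u^o$ has zero boundary values. It has one sign in $\CC_+$, so it is a multiple of $\Im z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $(U_n,u_n)$ be any sequence of $\beta_n$-pairs with $\beta_n\to0$. We pass to subsequences without further mention.

\textsf{Step 1. Rescaling.} Fix $K$ with $K^{1/4}>C_0$ and put $N_n(r):=M_n(r)+r^{2/3}$. Since $N_n(r)\sim r^{2/3}$ at infinity, there is a least $r_n\ge1$ such that
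\begin{equation}\label{dbl}
N_n(Kr)\le K^{5/4}N_n(r),\qquad r\ge r_n .
\end{equation}
Then $N_n(tr)\le(Kt)^{5/4}N_n(r)$ for $t\ge1$ and $r\ge r_n$.

Let $s_n\ge r_n$. The functions $U_n(s_nz)/N_n(s_n)$ are locally bounded, and the rescaled error in \eqref{pair} tends to zero locally uniformly in $\Sigma_0$. So a subsequence of $u_n(s_nz)/N_n(s_n)$ converges locally uniformly in $\Sigma_0$ to a harmonic function $u$. We call it a \emph{limit at $(s_n)$}. The rescaled $U_n$ converge to $|u|$ almost everywhere and locally boundedly. Hence $u$ is admissible, and the mean value inequality gives $M_n(ts_n)/N_n(s_n)\to M(t)$ for $t>0$.

In Steps 2--4 we prove the following assertion:
\begin{equation}\label{claim}
\text{if $u$ is a limit at $(r_n)$, then $u^e$ does not change sign.}
\end{equation}

\textsf{Step 2. A range of expanding limits.} Suppose that $u^e$ changes sign. By Lemma~\ref{lem:adm}(ii), $M(t)/t^{3/4}\to\iy$. Choose $t_k\to\iy$ such that this ratio attains its maximum over $[1,t_k]$ at $t_k$. By \eqref{dbl}, a subsequence of $u(t_kz)/M(t_k)$ converges to an admissible function $u_*$, and $|u_*(z)|\le|z|^{3/4}$ for $|z|\le1$. Lemma~\ref{lem:adm}(ii) and the subharmonicity of $|u^e|$ show that $u_*^e\not\equiv0$. So $u_*$ is expanding. Since $t_k^{2/3}=o(M(t_k))$, a diagonal choice makes $u_*$ a limit at some $(\rho_n)$ with $\rho_n\ge r_n$. We may assume that $u_*^e>0$ on $(0,\iy)$.

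Fix $c>|\Lambda_*(1)|$ and consider the conditions
\begin{equation}\label{trap}
u_n^e(r)>0,\qquad r(u_n^e)'(r)>\tfrac34u_n^e(r),\qquad|\Lambda_n(r)|<c .
\end{equation}
By Lemma~\ref{lem:adm}(iii), they hold on $[\rho_n,t\rho_n]$ for each fixed $t$ and large $n$. They cannot hold for all $r\ge\rho_n$, because $u_n^e(r)=O(\sqrt r)$. Let $R_n>\rho_n$ be the first point where one of them fails. Then $R_n/\rho_n\to\iy$.

Let $s_n\le R_n$ and $s_n/\rho_n\to\iy$. We show that any limit $u$ at $(s_n)$ is expanding, with $u^e(1)>0$. The ratio $u_n^e(r)/r^{3/4}$ increases on $[\rho_n,R_n]$. So $u_n^e(s_n)\ge\delta s_n^{2/3}$ for some $\delta>0$, whence $M_n(s_n)\asymp N_n(s_n)$ and $u\not\equiv0$. Moreover,
$$
0\le u^e(r)\le r^{3/4}u^e(1)\quad(r\le1),\qquad|u^o(i)|\le cu^e(1).
$$
If $u^e\equiv0$, the last inequality and Lemma~\ref{lem:adm}(i) give $u^o\equiv0$, which is impossible. So $u$ is expanding, and $u^e(1)>0$ by Lemma~\ref{lem:adm}(iii).

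Taking $s_n=R_n$, we see that the first two conditions in \eqref{trap} still hold at $R_n$ for large $n$. Thus $|\Lambda_n(R_n)|=c$. After replacing $z$ by $\bar z$ if necessary, $\Lambda_n(R_n)=c$.

\textsf{Step 3. Reduction to linear limits.} Let $|\Lambda_*(1)|<c'<c$, and let $R_n'$ be the last point of $[\rho_n,R_n]$ with $\Lambda_n=c'$. Then $R_n'/\rho_n\to\iy$.

A limit at $(R_n)$ has $|\Lambda|\le c$ on $(0,1]$ and $\Lambda(1)=c$. By Lemma~\ref{lem:adm}(iii), it is a positive multiple of $\Re z+c\Im z$. It follows that $R_n/R_n'\to\iy$. A limit at $(R_n')$ then has $\Lambda\ge c'$ on $[1,\iy)$ and $\Lambda(1)=c'$. So it is a positive multiple of $\Re z+c'\Im z$.

Fix $\eta\in(0,\pi/2)$ with $\tan\eta<\min(c/2,1/c)$. We can choose $c'$ so that, for large $n$,
\begin{equation}\label{sign}
u_n(z)<0\quad\text{if}\quad R_n'\le|z|\le R_n,\quad\eta/2\le|\arg(-z)|\le\eta .
\end{equation}
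Indeed, otherwise let $c'\to c$ and take a diagonal sequence of points $z_n$ violating \eqref{sign}. A limit at $(|z_n|)$ is expanding and has $\Lambda=c$ on $[1/2,1]$ or on $[1,2]$. So it is a positive multiple of $\Re z+c\Im z$. This function is negative for $|\arg(-z)|\le\eta$, a contradiction.

\textsf{Step 4. Green's formula.} It remains to exclude the slow increase of $\Lambda_n$ from $c'$ to $c$. Put $c''=(c+c')/2$. The function
$$
H(z):=(\Im z-c''\Re z)/|z|^2
$$
is harmonic for $z\ne0$ and positive for $|\arg(-z)|\le\eta$. Let $\xi$ be smooth and nonincreasing, with $\xi=1$ on $[0,1/2]$ and $\xi=0$ on $[1,\iy)$. Define
$$
\zeta_n:=H(z)\Big(\xi\Big(\frac{|z|}{R_n}\Big)-\xi\Big(\frac{|z|}{2R_n'}\Big)\Big),\qquad
v_n:=\begin{cases}U_n,&|\arg(-z)|<\eta/2,\\-u_n&\text{elsewhere.}\end{cases}
$$
Let $0\le\chi\le1$ be a smooth function of the argument, equal to $1$ for $|\arg(-z)|\le\eta/2$ and to $0$ for $|\arg(-z)|\ge\eta$. Harmonicity of $u_n$ and subharmonicity of $U_n$ give
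$$
\int v_n\Delta((1-\chi)\zeta_n)=0,\qquad\int U_n\Delta(\chi\zeta_n)\ge0 .
$$
On the support of $\chi\zeta_n$, \eqref{pair} and \eqref{sign} give $|v_n-U_n|\le\beta_n(1+\log|z|)$. Also $|\Delta(\chi\zeta_n)|\le C|z|^{-3}$. Hence
\begin{equation}\label{green}
I_n(R_n)-I_n(2R_n')=\int v_n\Delta\zeta_n\ge-C\beta_n\frac{1+\log R_n'}{R_n'},
\end{equation}
where
$$
I_n(R):=\int_{R/2<|z|<R}v_n\,\Delta\big(H\xi(|z|/R)\big).
$$
If $v_n$ is replaced by $v=-(\Re z+\gamma\Im z)$, Green's formula shows that this integral equals $2\int_0^{2\pi}(vH)(e^{i\phi})\,d\phi=2\pi(c''-\gamma)$. By Step~3 and bounded convergence, for large $n$,
$$
I_n(R_n)<0,\qquad I_n(2R_n')\ge\delta N_n(R_n')/R_n'\ge\delta(R_n')^{-1/3},
$$
with a fixed $\delta>0$. This contradicts \eqref{green} and proves \eqref{claim}.

\textsf{Step 5. Conclusion.} If $r_n>1$, then equality holds in \eqref{dbl} at $r=r_n$. But \eqref{claim} and Lemma~\ref{lem:adm}(ii) give
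$$
\limsup_{n\to\iy}N_n(Kr_n)/N_n(r_n)\le C_0K<K^{5/4}.
$$
So $r_n=1$ for large $n$. Since the sequence was arbitrary, (i) holds for all sufficiently small $\beta$, with $C=2K^{5/4}$.

If (ii) failed for arbitrarily small $\beta$, we would obtain a limit at $r_n=1$ with $M(1)=1/2$, $u^e(1)=0$ and $u^o(i)=0$. By \eqref{claim}, Lemma~\ref{lem:adm}(i) and the maximum principle, both $u^e$ and $u^o$ would vanish identically. This contradicts $M(1)=1/2$.
\end{proof}

\end{document}
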